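\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tL}{\widetilde{\mathcal{L}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
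\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\nn}{\|\cdot\|}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Universality for stochastic active scalars]{Universal inertial-range statistics of 2D active scalars\\ driven by Kraichnan noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $2$D active scalars driven by incompressible Kraichnan noise of regularity $\alpha$: the Euler equations for every $\alpha\in(0,1)$, and the SQG and IPM equations for $\alpha\in(0,1/2)$. We prove that, uniformly in the viscosity, their inertial-range statistics are those of the passive scalar.
First, for every nonzero datum in $L^1_x\cap L^\infty_x$ and every $p>1$, the structure function of order $p$ is asymptotic to $A|h|^{\zeta_p}$, where $A>0$ and $\zeta_p$ depends only on $\alpha$ and $p$.
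Second, the multipoint statistics of order $p$ are isotropic and universal, up to the single amplitude $A$. Both results also hold for arbitrary adapted drifts of subcritical H\"older regularity.
Finally, $\zeta_p$ is strictly concave, so that the nonlinear models are intermittent; they also dissipate anomalously on every time interval.
The proof rests on a Perron--Frobenius theorem for the operator which transfers statistics from one scale to the next.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the small-scale statistics of solutions to
\begin{equation}\label{eq:main}
\mathrm d\theta^\nu+b^\nu\cdot\nabla\theta^\nu\dd t+\circ\dd W\cdot\nabla\theta^\nu=\nu\Delta\theta^\nu\dd t,\qquad \theta^\nu|_{t=0}=\theta_0,
\end{equation}
on $\R^2$, for small viscosity $\nu\in(0,1)$. Here $W$ is the incompressible Kraichnan noise with H\"older exponent $\alpha\in(0,1)$, see Section~\ref{ss:noise}, and the drift $b^\nu$ is divergence-free. For $b^\nu=0$ this is Kraichnan's passive scalar \cite{Kra68}. Our interest is in the active case $b^\nu=\mathscr R\theta^\nu$, where $\mathscr R$ is
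\begin{itemize}
\item the Biot--Savart operator $\mathscr R_{BS}=-\nabla^\perp(-\Delta)^{-1}$, so that $\theta^\nu$ is the vorticity of a $2$D fluid; or
\item a divergence-free Calder\'on--Zygmund convolution operator $\mathscr R_{CZ}$, such as $\nabla^\perp(-\Delta)^{-1/2}$ (the SQG equation) or $\nabla^\perp(-\Delta)^{-1}\partial_1$ (the IPM equation).
\end{itemize}

Galeati, Luongo and Pappalettera \cite{GLP26} asked which turbulent features of the passive model survive the nonlinearity. For bounded data they proved a gain of $1-\alpha$ derivatives in mean square, for Euler with any $\alpha$ and for $\mathscr R_{CZ}$ with $\alpha<1/2$. For Euler with $\alpha<1/2$ and finite energy, they showed that this gain is sharp and that enstrophy is dissipated. These results describe increments at second order. The most characteristic predictions for the passive model, however, concern moments of higher order, and they lead to three questions.
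\begin{itemize}
\item \emph{Power laws}: does every structure function obey a power law in the inertial range?
\item \emph{Universality}: are the exponents, and the finer small-scale statistics, independent of the datum and of the constitutive law $\mathscr R$?
\item \emph{Intermittency}: do the exponents deviate from dimensional analysis?
\end{itemize}
We answer all three in the affirmative, in the whole range of $\alpha$ that is scaling subcritical for bounded data.

\begin{ass}\label{ass}
The datum $\theta_0\in L^1_x\cap L^\infty_x$ is deterministic and nonzero, and one of the following holds:
\begin{itemize}
\item[a)] $b^\nu=\mathscr R_{BS}\theta^\nu$ and $\alpha\in(0,1)$;
\item[b)] $b^\nu=\mathscr R_{CZ}\theta^\nu$ and $\alpha\in(0,1/2)$;
\item[c)] $\{b^\nu\}_\nu$ is any family of progressive divergence-free fields which is bounded in $L^\infty_{\omega,t}C^\gamma_x$, for some $\gamma\in[0,1]$ with $\gamma>2\alpha-1$. Here $C^0_x$ stands for $L^\infty_x$.
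\end{itemize}
\end{ass}

There is no smallness condition. Case c) contains the passive scalar, and it allows the drift to depend on the past of $\theta^\nu$ and $W$ in any way.

\subsection{Universal power laws}

A \emph{time weight} is a nonzero function $0\leq\varphi\in C_c((0,\infty))$. With $\delta_hf=f(\cdot+h)-f$, the structure function of order $p$ is
\[
S^\nu_p(h):=\int\varphi(t)\,\EE\|\delta_h\theta^\nu_t\|_{L^p_x}^p\dd t .
\]
The inertial range consists of the lengths $\nu^{1/(2\alpha)}\ll\ell\ll1$. Accordingly, by the \emph{inertial limit} we mean
\[
\eps_\ell:=\ell+\nu\ell^{-2\alpha}\to0,
\]
with no other relation between $\ell$ and $\nu$.

\begin{thm}[Universal power laws]\label{thm:power}
For every $\alpha\in(0,1)$ and $p\in(1,\infty)$ there is an exponent $\zeta_p$, depending only on $\alpha$ and $p$, with the following property. Under Assumption~\ref{ass}, for every time weight there are amplitudes $A_p^\nu$ with $0<\inf_\nu A_p^\nu\leq\sup_\nu A_p^\nu<\infty$ such that
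\[
S_p^\nu(h)=\big(A_p^\nu+o(1)\big)\,|h|^{\zeta_p}\qquad\text{as }\eps_{|h|}\to0 .
\]
\end{thm}

Thus the Euler vorticity, the SQG temperature, the IPM density and the passive scalar share all their exponents. For Euler the statement includes the Kolmogorov value $\alpha=2/3$. There is no loss in the exponent, the lower bound holds for every datum and every time window, and the amplitude does not depend on the direction of $h$.

\subsection{Universality of the small-scale statistics}

Theorem~\ref{thm:power} is a special case of a statement about general local observables. Let $w$ be the probability density on $\R^2$ proportional to $\exp(-\langle y\rangle^{1-\alpha})$, where $\langle y\rangle=(1+|y|^2)^{1/2}$. Let $X=X_p$ be the space $L^p(w)$ modulo constants, with norm
\[
\|f\|=\Big\|f-\int fw\Big\|_{L^p(w)}.
\]

\begin{definition}
An \emph{observable of order $p$} is a map $\Phi:X_p\to\R$ such that $\Phi(cf)=c^p\Phi(f)$ for $c\geq0$ and, for a smallest constant $\Lip(\Phi)<\infty$,
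\[
|\Phi(f)-\Phi(g)|\leq\Lip(\Phi)\,\|f-g\|\,(\|f\|+\|g\|)^{p-1}.
\]
Its averages at scale $\ell$ are
\[
\cM_{t,\ell}(\Phi):=\int_{\R^2}\EE\,\Phi\big(\theta^\nu_t(x+\ell\,\cdot)\big)\dd x,\qquad
\cM_{\varphi,\ell}(\Phi):=\int\varphi(t)\,\cM_{t,\ell}(\Phi)\dd t .
\]
\end{definition}

For instance, let $F:\R^k\to\R$ be locally Lipschitz and positively $p$-homogeneous. Then $\Phi(f)=\fint_{|y|<1}F(\delta_{y_1}f,\dots,\delta_{y_k}f)\dd y$ is an observable, and its average is the multipoint structure function
\[
\iint\varphi(t)\,\EE\,F\big(\delta_{\ell y_1}\theta^\nu_t(x),\dots,\delta_{\ell y_k}\theta^\nu_t(x)\big)\dd x\dd t .
\]
In particular $S_p^\nu(\ell e)=\cM_{\varphi,\ell}(\Phi_e)$ for $\Phi_e(f):=\fint_{|y|<1}|\delta_ef|^p$ and $|e|=1$.

\begin{thm}[Universal statistics]\label{thm:univ}
For every $\alpha\in(0,1)$ and $p\in(1,\infty)$ there is a linear functional $\Lambda_p$ on observables of order $p$, depending only on $\alpha$ and $p$, such that in the setting of Theorem~\ref{thm:power}
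\[
\ell^{-\zeta_p}\cM_{\varphi,\ell}(\Phi)=A_p^\nu\,\Lambda_p(\Phi)+o(1)\qquad\text{as }\eps_\ell\to0,
\]
uniformly over $\Lip(\Phi)\leq1$. The functional $\Lambda_p$ is invariant under rotations and reflections of $\R^2$ and under $f\mapsto-f$.
\end{thm}

At each order, therefore, a single number is all that the small scales retain of the datum, the time window and the nonlinearity. Ratios of averages of the same order converge to universal constants. This is Kolmogorov's hypothesis of local isotropy and universality, in the form that allows for intermittency.

\subsection{Intermittency and anomalous dissipation}

The next statement shows that the agreement of the exponents cannot be explained by dimensional analysis, which would give $\zeta_p=p(1-\alpha)$.

\begin{thm}[Intermittency]\label{thm:interm}
We have $\zeta_2=2(1-\alpha)$. On $(1,\infty)$, the function $\zeta_p$ is strictly increasing and strictly concave, and $\zeta_p/p$ is strictly decreasing. In particular, under Assumption~\ref{ass}, the flatness $S^\nu_4(h)/S^\nu_2(h)^2$ diverges like a negative power of $|h|$ in the inertial limit.
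\end{thm}

\begin{cor}\label{cor}
Let Assumption~\ref{ass} hold, let $\varphi$ be a time weight and let $p\in(1,\infty)$.
\begin{itemize}
\item[i)] There is $c>0$ such that, for all small $\nu$,
\[
\iint\varphi(t)\,\EE\big(\nu|\nabla\theta^\nu_t|^2\big)^{p/2}\dd x\dd t\geq c\,\nu^{(\zeta_p-p(1-\alpha))/(2\alpha)} .
\]
Hence there is anomalous dissipation on every time interval $(p=2)$, and the higher moments of the dissipation field diverge as powers of $\nu^{-1}$.
\item[ii)] In cases a) and b), $A^\nu_p$ has a limit $A_p>0$ as $\nu\downarrow0$. Theorems~\ref{thm:power} and~\ref{thm:univ} hold with $\nu=0$ and amplitude $A_p$ for the unique inviscid solution given by \cite[Theorem~1.11]{GLP26}.
\end{itemize}
\end{cor}

\begin{rmk}
We do not compute $\zeta_p$ for $p\neq2$, and we obtain no rate for the $o(1)$ terms. We make no claim for $\mathscr R_{CZ}$ with $\alpha\geq1/2$, where a bounded drift is no longer subcritical. The restriction to positive times is necessary: by \cite{BP26}, on intervals $[0,T]$ a generic passive scalar has no exponent larger than $\zeta_2$.
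\end{rmk}

Let us describe the proof. In the nonlinear case the correlation functions solve no closed equations. Except for Euler with $\alpha<1/2$, the drift is also too rough to be removed by a Girsanov transform. It is small at small scales, but high moments are carried by rare events, so errors must be measured relative to the very moment one is estimating.

We follow the solution for one turnover time in a frame which moves with the eddies of size $\ell$, and then magnify by a factor $2$. This defines a \emph{transfer operator} $\cL$ on observables, the same for all models, such that roughly
\begin{equation}\label{eq:heur}
\cM_{\ell/2}(\Phi)=\cM_\ell(\cL\Phi)+O(\eps_\ell^\vartheta)\,\cM_\ell(\nn^p),\qquad\vartheta>0 .
\end{equation}
The factors $\eps_\ell^\vartheta$ are summable over the dyadic scales of the inertial range. Anomalous regularization gives compactness for $\cL$, and the ability of the noise to rearrange the scalar gives irreducibility. We deduce that $\cL$ has a simple dominant eigenvalue, which is $2^{-\zeta_p}$.

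It remains to exclude that the nonlinearity steers the solution away from the dominant mode. The eigenfunction turns out to be the $p$-th power of a \emph{norm}. By compactness, a solution avoiding it would have increments of size $o(\ell)$, so it would vanish. We rule this out separately.

\subsection{Related literature}

\subsubsection{Active and passive scalars}
The comparison between the two is a classical problem in turbulence, see the review \cite{CCMV04}. Ching, Cohen, Gilbert and Procaccia \cite{CCGP02} conjectured that, under generic conditions, the even-order correlations of an active scalar are governed by the same anomalous modes as those of a passive scalar in the same flow. Simulations show agreement in some systems and disagreement in others \cite{CCMV04}. Those works concern flows without transport noise. Theorem~\ref{thm:univ} proves a statement of this type for \eqref{eq:main}.

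\subsubsection{Anomalous scaling}
For the passive model, anomalous exponents were predicted in \cite{Kra94} and computed perturbatively in \cite{GK95,CFKL95,BGK96}. The second-order theory is rigorous, see \cite{GGM26,DGP25,Row25}. Armstrong and Zahedi \cite{AZ26} recently proved anomalous scaling, with the exponents identified to leading order, for a steady passive scalar in a frozen random flow with small Hurst exponent. They compare the solution to a product of random matrices. The view of $\zeta_p$ as a Perron--Frobenius eigenvalue of a rescaled dynamics appears in the work of Mailybaev and Thalabard on shell models, see \cite{MT26} and its references.

Our analysis of $\cL$ adapts finite-dimensional ideas: invariant norms \cite{Pro97} and tilted kernels for random matrix products \cite{GuLP16}. The contraction argument is of the kind used in \cite{HM08}. The moving frame is a mollified version of the quasi-Lagrangian variables of \cite{BL87}.

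\subsubsection{Nonlinear equations with Kraichnan noise}
Well-posedness through negative Sobolev norms originates in \cite{CM26} and was refined in \cite{BG26,GLP26}; we use this technique in the appendix. Second-order regularity and dissipation are studied in \cite{GLP26} and, on the torus, in \cite{LT26}. Corollary~\ref{cor}~i) gives anomalous dissipation, as in \cite[Theorem~1.14]{GLP26}, for Euler with every $\alpha$ and for SQG and IPM with $\alpha<1/2$.

\subsection{Structure of the paper}
Section~\ref{s:prelim} contains preliminaries. In Section~\ref{s:transfer} we construct $\cL$ and prove the Perron--Frobenius theorem. Section~\ref{s:active} establishes \eqref{eq:heur} and Theorems~\ref{thm:power} and~\ref{thm:univ}. Theorem~\ref{thm:interm} and Corollary~\ref{cor} are proved in Section~\ref{s:interm}. Appendix~\ref{s:app} contains two stability estimates.

\section{Notation and Preliminaries}\label{s:prelim}

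\subsection{Notation}
We set $\beta:=1-\alpha$, so that the turnover time at scale $\ell$ is $\ell^{2\beta}$. We write $a\lesssim b$ for $a\leq Cb$; constants never depend on $\nu$ or $\ell$. The letter $\vartheta$ denotes a positive exponent which may decrease from one statement to the next. The disc of radius $r$ is $\DD_r$, the square $[-R,R]^2$ is $\Box_R$, and $f_D$ is the mean of $f$ on $D$. We fix a smooth radial probability density $\chi$ supported in $\DD_1$ and put $\chi_\varrho=\varrho^{-2}\chi(\cdot/\varrho)$.

We use the standard theory of \eqref{eq:main} for $\nu>0$, as recalled in \cite[Section~2.4]{GLP26}. Solutions belong to $L^2_tH^1_x$, and all their $L^q_x$ norms are almost surely nonincreasing. Hence $\|b^\nu\theta^\nu\|_{L^1_x}\lesssim1$ in all cases, and case a) is contained in case c) with $\gamma=\alpha$. Lowering $\gamma$ if needed, we assume $\gamma\leq\alpha$ in case c). In case b) we put $\gamma=0$. From now on we omit the superscript $\nu$.

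\subsection{Structure of the noise}\label{ss:noise}
For $m\in(0,1]$, let $W^m$ be a Wiener process with spatial covariance
\[
C_m(y)=\int_{\R^2}e^{ik\cdot y}P^\perp_k\,E_m(k)\dd k,\qquad E_m(k):=(m^2+|k|^2)^{-1-\alpha},
\]
where $P_k^\perp$ is the projection orthogonal to $k$. The noise in \eqref{eq:main} is $W=W^1$. A change of variables shows that $\ell^{-1}W_{\ell^{2\beta}t}(\ell y)$ has the law of $W^\ell_t(y)$. Let $Q_m=C_m(0)-C_m$. By isotropy $Q_m(h)h=Q^\parallel_m(|h|)h$, and directly from the integral
\begin{equation}\label{eq:Q}
r^{2\alpha}\lesssim Q_m^\parallel(r)\lesssim r^{2\alpha}\quad(r,m\leq1),\qquad Q_1^\parallel(r)\gtrsim1\quad(r\geq1).
\end{equation}
The noise seen from the moving frame is $V^m:=W^m-(\chi*W^m)(0)$. Its variance matrix at $y$ is
\[
a_m(y)=C_m(0)-2\chi*C_m(y)+\chi*\chi*C_m(0)=\int|e^{ik\cdot y}-\hat\chi(k)|^2P_k^\perp E_m(k)\dd k,
\]
with $\hat\chi(0)=1$. It is bounded and divergence-free. We have $|e^{ik\cdot y}-\hat\chi(k)|\lesssim1\wedge|k|\langle y\rangle$ and $\int|k|^2(|k|^{-2-2\alpha}-E_m)\dd k=Cm^{2\beta}$. Therefore, uniformly in $0<m'\leq m\leq1$,
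\begin{equation}\label{eq:a}
|a_m(y)|\lesssim\langle y\rangle^{2\alpha},\qquad|a_{m'}(y)-a_m(y)|\lesssim m^{2\beta}\langle y\rangle^2 .
\end{equation}

\subsection{Linear equations and Yaglom's relation}\label{ss:linear}
Let $(V,a)$ be either $(W^m,C_m(0))$ or $(V^m,a_m)$. Given $\kappa>0$ and a bounded, progressive, divergence-free drift $B$, we consider
\begin{equation}\label{eq:lin}
\mathrm d\langle\Theta,\psi\rangle=\big\langle\Theta,(B\cdot\nabla+\tfrac12a:D^2+\kappa\Delta)\psi\big\rangle\dd t+\langle\Theta\nabla\psi,\mathrm dV\rangle,\qquad\psi\in C_c^\infty .
\end{equation}
This is the It\^o form of transport by $B\dd t+\circ\dd V$ with diffusivity $\kappa$. For data in $L^2_x$ it has a unique variational solution \cite{RL18}. By It\^o's formula \cite{Kry13}, if $F$ is convex with $F''$ bounded and continuous, then $F(\Theta)$ solves the same equation with the nonpositive source $-\kappa F''(\Theta)|\nabla\Theta|^2$. In particular the $L^q_x$ norms do not increase.

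For $0\leq s<t$ and $r>0$ define
\begin{gather*}
G_t(h)=\EE\langle\Theta_t,\Theta_t(\cdot+h)\rangle,\qquad Y_t(h)=\EE\int\delta_hB_t\,|\delta_h\Theta_t|^2\dd y,\\
\cD_{s,t}(r)=\int_s^t\fint_{|h|=r}\EE\|\delta_h\Theta_{t'}\|_{L^2_x}^2\dd t'.
\end{gather*}
For both choices of $V$, the increment $V(y+h)-V(y)$ has variance matrix $2Q_m(h)$. It\^o's formula thus gives $\partial_tG=\Div\big((Q_m+2\kappa)\nabla G+\frac12Y\big)$. Since $\Theta\in L^2_{\omega,t}H^1_x$, time integrals of $G$ are $C^2$ and those of $Y$ are continuous. Integrating over $[s,t]\times\DD_r$ gives Yaglom's relation
\begin{equation}\label{eq:yaglom}
\big(Q^\parallel_m(r)+2\kappa\big)\,\cD_{s,t}'(r)=r\fint_{\DD_r}(G_s-G_t)+\int_s^t\fint_{|h|=r}\frac h{|h|}\cdot Y_{t'}(h)\dd t' .
\end{equation}
It also holds for \eqref{eq:main} in case b), where $b$ is bounded in every $L^q_x$ with $1<q<\infty$.

\subsection{Stirring}\label{ss:stir}
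A \emph{stirring map} is the time-one flow of a divergence-free field $v\in C_c^\infty((0,1)\times\R^2)$. These maps form a group. We use the following approximation theorem \cite[Section~1]{BrG03}. If $\pi$ is a nonnegative measure on $\Box_R\times\Box_R$ whose two marginals are Lebesgue measure, then there are stirring maps $\phi_j$, equal to the identity outside $\Box_R$, such that $(\mathrm{id},\phi_j)_\#(\mathrm dy|_{\Box_R})\rightharpoonup\pi$. By density of continuous functions,
\begin{equation}\label{eq:BG}
\int_{\Box_R}\psi\,(f\circ\phi_j)\dd y\to\int\psi(y)f(y')\dd\pi(y,y')\qquad(f\in L^p,\ \psi\in L^{p'}).
\end{equation}

The noise can imitate a fast stirring. Given $v$ as above and $\sigma\in(0,1/2)$, Girsanov's theorem provides a measure $\PP^\sigma\sim\PP$ under which $W^m_t-\int_0^t\sigma^{-1}v_{s/\sigma}\dd s$ is a Wiener process with covariance $C_m$. The squared Cameron--Martin norm of $v_s$ is a constant times $\int|\hat v_s|^2/E_m\lesssim\|v_s\|^2_{H^{1+\alpha}_x}$. Hence
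\begin{equation}\label{eq:girs}
\EE\big[(\mathrm d\PP^\sigma/\mathrm d\PP)^2\big]\leq e^{C_v/\sigma},\qquad\text{uniformly in }m\leq1 .
\end{equation}

\section{The transfer operator}\label{s:transfer}

We fix $p\in(1,\infty)$. Unless stated otherwise, constants in this section depend only on $\alpha,\gamma,p$.

\subsection{One step of the cascade}

\begin{definition}
Let $\eps\in(0,1]$. An \emph{$\eps$-system} is equation \eqref{eq:lin} on the time interval $[0,1]$, on any filtered probability space, with $V=V^m$ and
\[
m,\kappa\in(0,\eps],\qquad(\chi*B_t)(0)=0,\qquad|B_t(y)-B_t(y')|\leq\eps|y-y'|^\gamma .
\]
It is \emph{free} if $B=0$. We write $U_tf$ for the solution with datum $f$.
\end{definition}

Note that $|B_t(y)|\leq2\eps\langle y\rangle^\alpha$. Put $w_2(y):=\exp(-2^\beta\langle y\rangle^\beta)$.

\begin{lem}\label{lem:apriori}
For every $\eps$-system, $f\in L^1_x\cap L^\infty_x$, $c\in\R$ and $\varpi\in\{w,w_2\}$, the process $e^{-Ct}\int|c+U_tf|^p\varpi$ is a supermartingale. Moreover
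\[
\sup_{t\leq1}\EE\int\langle y\rangle^4|U_tf|^2\lesssim\int\langle y\rangle^4f^2,\qquad
\int_0^1\EE\|U_tf\|^2_{H^{\beta/2}_x}\dd t\lesssim\|f\|_{L^2_x}^2 .
\]
\end{lem}

\begin{proof}
Both weights satisfy $\langle y\rangle^\alpha|\nabla\varpi|+\langle y\rangle^{2\alpha}|D^2\varpi|\lesssim\varpi$. By \eqref{eq:a}, $(B\cdot\nabla+\frac12a_m:D^2+\kappa\Delta)\varpi\leq C\varpi$. The first claim follows by testing the subsolution $|c+U_tf|^p$ against $\varpi$, after a smooth convex approximation of the power. The second follows in the same way, with the weights $\langle y\rangle^4\langle\delta y\rangle^{-4}$ and $\delta\downarrow0$.

For the last claim, which is a case of the regularization estimate of \cite{GLP26}, let $\cD=\cD_{0,1}$. By \eqref{eq:Q} and \eqref{eq:yaglom},
\[
\cD'(r)\leq Cr^{1-2\alpha}\|f\|_{L^2_x}^2+Cr^{\gamma-2\alpha}\cD(r),\qquad r\leq1 .
\]
Since $\cD(0)=0$ and $\gamma-2\alpha>-1$, Gr\"onwall's lemma gives $\cD(r)\lesssim r^{2\beta}\|f\|^2_{L^2_x}$. This bounds the Gagliardo seminorm of order $\beta/2$.
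\end{proof}

We set $U_t1=1$ and extend $U_t$ to $L^p(w)$ by density. Let $\tau$ be uniform on $[0,1]$ and let $\eta$ be a standard Gaussian vector, independent of each other and of the system. One step of the cascade is the random linear map
\[
Af(y):=(U_\tau f)(\eta+y/2).
\]
The random time lets us work with time-integrated regularity. The random shift will be used for irreducibility. Subadditivity of $r\mapsto r^\beta$ gives $\EE\,w(2(y-\eta))\lesssim w_2(y)$, so Lemma~\ref{lem:apriori} yields $\EE\|Af\|^p\lesssim\int|f|^pw_2$. Thus, with $c_0=2^\beta-1$,
\begin{equation}\label{eq:tail}
\EE\|Af\|^p\lesssim\|f\|^p,\qquad\EE\|A(f\one_{\DD_R^c})\|^p\lesssim e^{-c_0R^\beta}\|f\|^p_{L^p(w)} .
\end{equation}

\begin{prop}\label{prop:kernel}
For every $f\in X$ there is a probability measure $\mu_f$ on $X$ such that, for every $\eps$-system, the $p$-Wasserstein distance satisfies
\[
\mathcal W_p\big(\mathrm{Law}(Af),\mu_f\big)\lesssim\eps^\vartheta\|f\| .
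\]
\end{prop}

\begin{proof}
Take an $\eps$-system with parameters $m,\kappa,B$, and let $m'\leq m$ and $\kappa'\leq\eps$. Add to $W^m$ an independent noise $W'$ with spectral density $E_{m'}-E_m\geq0$. The sum has the law of $W^{m'}$. Let $U',A'$ refer to the free system with this noise and diffusivity $\kappa'$, with the same $\tau$ and $\eta$. We claim that
\begin{equation}\label{eq:couple}
\big(\EE\|A'f-Af\|^p\big)^{1/p}\lesssim\eps^\vartheta\|f\| .
\end{equation}
For a free system the law of $Af$ depends only on $(m,\kappa)$. So \eqref{eq:couple} shows that these laws are Cauchy as $(m,\kappa)\to0$, and that their limit $\mu_f$ has the required property.

First let $f$ be bounded and supported in $\DD_R$, $R\geq1$. Put $\Theta=Uf$, $\Theta'=U'f$ and $\Xi=\Theta'-\Theta$. Lemma~\ref{lem:H-1} applies with $V'=W'-(\chi*W')(0)$, $a'=a_{m'}-a_m$ and
\[
J=-B\Theta,\qquad S=\tfrac12a'\Theta'+(\kappa'\Theta'-\kappa\Theta)\mathrm{Id},\qquad g=\Theta' .
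\]
By \eqref{eq:a} and Lemma~\ref{lem:apriori}, $\sup_t\EE\|\Xi_t\|_{\dot H^{-1}_x}^2\lesssim\eps^{\beta}R^4\|f\|^2_{L^2_x}$. Interpolating with the $H^{\beta/2}_x$ bound, we obtain the case $q=2$ of
\[
\|\Xi\|_{L^q(\Omega\times[0,1]\times\R^2)}\lesssim R^2\eps^{\vartheta_0}\|f\|_{L^q_x},\qquad\vartheta_0=\vartheta_0(q,\alpha)>0 .
\]
The map $f\mapsto\Xi$ is linear, and it has norm at most $2$ for $q=1$ and $q=\infty$. By the Riesz--Thorin theorem the estimate holds for $q=p$.

For general $f$, take the representative with $\int fw=0$ and split it at radius $R$. Since $\|f\one_{\DD_R}\|_{L^p_x}\lesssim e^{R^\beta/p}\|f\|$, the last estimate and \eqref{eq:tail} bound the left-hand side of \eqref{eq:couple} by
\[
C\big(R^2e^{R^\beta/p}\eps^{\vartheta_0}+e^{-c_0R^\beta/p}\big)\|f\| .
\]
The choice $R^\beta=1+\vartheta_0\log(1/\eps)$ proves the claim.
\end{proof}

The kernel $\mu$ is defined by free systems alone. It therefore depends neither on the model nor, for $f$ belonging to two of the spaces $X_p$, on $p$. It commutes with multiplication by real numbers and with the action of $O(2)$. The \emph{transfer operator} is
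\[
\cL\Phi(f):=\int_X\Phi\dd\mu_f .
\]
By Proposition~\ref{prop:kernel} and H\"older's inequality, every $\eps$-system satisfies
\begin{equation}\label{eq:onestep}
|\EE\,\Phi(Af)-\cL\Phi(f)|\lesssim\eps^\vartheta\Lip(\Phi)\|f\|^p .
\end{equation}
We record two consequences of the linearity of $A$, which pass to the limit. If $\mathfrak n$ is a bounded seminorm on $X$, then so is $\mathfrak n':=(\cL\mathfrak n^p)^{1/p}$. If in addition
\begin{equation}\label{eq:lip}
|\Phi(f)-\Phi(g)|\leq\mathfrak n(f-g)\,\big(\mathfrak n(f)+\mathfrak n(g)\big)^{p-1},
\end{equation}
then $\cL\Phi$ satisfies \eqref{eq:lip} with $\mathfrak n'$, by the H\"older and Minkowski inequalities. In particular $\cL$ maps observables to observables. We put $N:=(\cL\nn^p)^{1/p}$ and note that
\begin{equation}\label{eq:feller}
\mathcal W_p(\mu_f,\mu_g)\leq N(f-g).
\end{equation}

\begin{lem}[Compactness]\label{lem:compact}
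If $f_j\rightharpoonup0$ in $X$, then $N(f_j)\to0$.
\end{lem}

\begin{proof}
Let $f\in L^1_x\cap L^\infty_x$ and $g=f-\chi_\varrho*f$, so that $\|g\|_{\dot H^{-1}_x}\lesssim\varrho\|f\|_{L^2_x}$. For a free system with $\kappa\leq\varrho^2$, Lemma~\ref{lem:H-1} gives $\EE\|U_tg\|^2_{\dot H^{-1}_x}\lesssim\varrho^2\|f\|^2_{L^2_x}$. The two interpolations of the previous proof then give $N(f-\chi_\varrho*f)\lesssim\varrho^\vartheta\|f\|_{L^p_x}$. Together with \eqref{eq:tail}, this yields, for $f\in L^p(w)$,
\[
N(f)\leq\big(Ce^{-c_0R^\beta/p}+C_R\varrho^\vartheta\big)\|f\|_{L^p(w)}+C\|\chi_\varrho*(f\one_{\DD_R})\|_{L^p_x}.
\]
The operator in the last term is compact. Apply this to the representatives of $f_j$ with $\int f_jw=0$, and let $j\to\infty$, then $\varrho\to0$, then $R\to\infty$.
\end{proof}

Since $X$ is reflexive, its closed balls are compact for $N$. The usual argument by contradiction also shows that, for every $\delta>0$, there are finitely many $\psi_i\in C_c^\infty$ with
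\begin{equation}\label{eq:finite}
N(g)\leq\delta\|g\|_{L^p(w)}+\sum_i|\langle g,\psi_i\rangle|\qquad\text{for all }g\in L^p(w).
\end{equation}

\subsection{Irreducibility}

Let $\cO_f$ be the support of $\mu_f$ for the seminorm $N$, that is,
\[
\cO_f:=\big\{g\in X:\ \mu_f(\{N(\cdot-g)\leq\delta\})>0\text{ for all }\delta>0\big\}.
\]
This set is closed for $N$. By Lemma~\ref{lem:compact} it is closed under weak limits of sequences.

\begin{lem}\label{lem:access}
Let $f\in X\setminus\{0\}$. There is a sign $\pm$ such that, for every bounded and compactly supported $g\geq0$, we have $\pm cg\in\cO_f$ for all sufficiently small $c>0$. In particular, the positive multiples of elements of $\cO_f$ are dense in $X$.
\end{lem}

\begin{proof}
\emph{Step 1.} We show that $g_\phi:=f(\phi(\cdot/2))\in\cO_f$ for every stirring map $\phi$. Constants may depend on $f$ and $\phi$. Write $\phi=\phi_1^{-1}$, where $\phi_t$ is the flow of $v$. Let $\dot Z_t=(\chi*v_t)(Z_t)$ with $Z_0=0$, and set $\tilde v_t=v_t(\cdot+Z_t)$. The field $\tilde v_t-(\chi*\tilde v_t)(0)$ has flow $\tilde\phi_t=\phi_t-Z_t$.

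Take a free system and the measure $\PP^\sigma$ of Section~\ref{ss:stir} associated with $\tilde v$. Under $\PP^\sigma$, the process $\Theta=Uf$ solves \eqref{eq:lin} with a drift of size $O(1/\sigma)$, which acts during $[0,\sigma]$ and has flow $\tilde\phi_{t/\sigma}$. The proof of Lemma~\ref{lem:apriori} shows that $\exp(-Ct-C(t\wedge\sigma)/\sigma)\int|\Theta_t|^pw$ is a supermartingale. By the maximal inequality and $p>1$,
\[
\EE^\sigma\sup_{t\leq1}\|\Theta_t\|_{L^p(w)}\lesssim1 .
\]
Given $\psi\in C_c^\infty$, test the equation with $\psi\circ\tilde\phi_1\circ\tilde\phi^{-1}_{(t/\sigma)\wedge1}$. The drift cancels the time derivative of the test function. The Burkholder--Davis--Gundy inequality gives
\[
\EE^\sigma\big|\langle\Theta_t-f\circ\tilde\phi_1^{-1},\psi\rangle\big|\leq C_\psi\sqrt\sigma,\qquad t\in[\sigma,2\sigma].
\]
(Both estimates are proved for $f\in L^1_x\cap L^\infty_x$ and extended by density.) Note that $f\circ\tilde\phi_1^{-1}=f(\phi(\cdot+Z_1))$.

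Let $\bar\PP^\sigma$ be $\PP^\sigma$ conditioned on $\{\tau\in[\sigma,2\sigma],\ |\eta+Z_1|<\sigma\}$. Under $\bar\PP^\sigma$, the mean of $\|Af\|_{L^p(w)}$ is bounded, and the mean of $|\langle Af-g_\phi,\psi\rangle|$ tends to zero with $\sigma$ for each $\psi$. Both facts are uniform in $m$ and $\kappa$. By \eqref{eq:finite}, for every $\delta>0$ there is $\sigma$ such that $\bar\PP^\sigma(N(Af-g_\phi)\leq\delta)\geq1/2$ for all free systems. By \eqref{eq:girs} and the Cauchy--Schwarz inequality, the $\PP$-probability of the same event is bounded below uniformly in $m$ and $\kappa$. The Portmanteau theorem gives $g_\phi\in\cO_f$.

\emph{Step 2.} As $f$ is not constant, it has different means on two discs. Hence there are a disc $D$, a sign, $c_1>0$ and a sequence $R\to\infty$ along which $\pm(f_D-f_{\Box})\geq c_1$, where $\Box=\Box_R$. For $g$ as in the statement and $R$ large, consider on $\Box\times\Box$ the density
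\[
\frac1{|\Box|}+s\,\big(g(y)-g_\Box\big)\Big(\frac{\one_D(y')}{|D|}-\frac1{|\Box|}\Big).
\]
Its marginals are Lebesgue measure. It is nonnegative if $0\leq s\leq s_0:=\min\{1/\|g\|_{L^\infty_x},|D|/\|g\|_{L^1_x}\}$. Its integral against $f(y')$ is $f_\Box+s(f_D-f_\Box)(g-g_\Box)$. For any $c\in(0,c_1s_0)$ we can choose $s$ so that this equals $c_R\pm cg$, where $c_R=f_\Box\mp cg_\Box$. By \eqref{eq:BG}, Step~1 and weak closedness, and since constants vanish in $X$,
\[
\pm cg(\cdot/2)+\big((f-c_R)\one_{\Box_R^c}\big)(\cdot/2)\in\cO_f .
\]
We have $|c_R|^p\lesssim\exp((\sqrt2R)^\beta)$ because $f\in L^p(w)$. As $\sqrt2<2$, it follows that $\int_{\Box_R^c}|f-c_R|^pw(2y)\dd y\to0$. Hence $\pm cg(\cdot/2)\in\cO_f$, which is the first claim after renaming $g$.

Finally, any bounded $g$ is the limit in $X$ of $(g\pm\|g\|_{L^\infty_x})\one_{\DD_R}$ as $R\to\infty$. This gives the density.
\end{proof}

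\subsection{A Perron--Frobenius theorem}

For $p$-homogeneous $\Phi$ write $|\Phi|_\infty=\sup_{\|f\|\leq1}|\Phi(f)|$. The sequence $|\cL^n\nn^p|_\infty$ is submultiplicative, and we define
\[
\rho:=\lim_{n\to\infty}\big|\cL^n\nn^p\big|_\infty^{1/n},\qquad\zeta_p:=-\log_2\rho,\qquad\tL:=\rho^{-1}\cL .
\]
Here $\rho\geq2^{-p}$. Indeed, for a free system $\EE U_t$ is the semigroup of the driftless diffusion with generator $\frac12a_m:D^2+\kappa\Delta$, which fixes $f(y)=y_1$. So $\EE Af=f/2$ in $X$. By Jensen's inequality $\cL\mathfrak n^p(f)\geq2^{-p}\mathfrak n^p(f)$ for every bounded seminorm $\mathfrak n$, and this can be iterated.

\begin{prop}\label{prop:norm}
There is a norm $H$ on $X$, invariant under $O(2)$, such that
\[
\tL H^p=H^p,\qquad H\leq\nn,\qquad H\lesssim N .
\]
For every $\lambda>0$ there is $C_\lambda$ such that
\begin{equation}\label{eq:lyap}
\tL\nn^p\leq\lambda\nn^p+C_\lambda H^p .
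\end{equation}
\end{prop}

\begin{proof}
For $s>\rho$ let $\Psi_s=\sum_{n\geq0}s^{-n}\cL^n\nn^p$ and $M_s=|\Psi_s|_\infty$. Then $\nn^p\leq\Psi_s\leq M_s\nn^p$ and
\[
\cL\Psi_s=s(\Psi_s-\nn^p)\leq s(1-1/M_s)\Psi_s .
\]
Hence $\rho\leq s(1-1/M_s)$, and $M_s\to\infty$ as $s\downarrow\rho$. The seminorms $H_s=(\Psi_s/M_s)^{1/p}$ have supremum $1$ on the unit ball and satisfy
\[
H_s^p=M_s^{-1}\nn^p+s^{-1}\cL H_s^p\leq M_s^{-1}\nn^p+\rho^{-1}N^p .
\]
They are thus asymptotically equicontinuous on the unit ball, which is compact for $N$. A subsequence converges uniformly there to an $O(2)$-invariant seminorm $H\neq0$, which satisfies the three displayed properties.

Suppose that $H(f)=0$ with $f\neq0$. Then $H=0$ $\mu_f$-almost everywhere. Since $H\lesssim N$, it vanishes on $\cO_f$, hence everywhere by Lemma~\ref{lem:access}. So $H$ is a norm.

If \eqref{eq:lyap} failed, there would be unit vectors $f_j$ with $H(f_j)\to0$ and $\inf_jN(f_j)>0$. Any weak limit point $f$ has $H(f)=0$, so $f=0$. This contradicts Lemma~\ref{lem:compact}.
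\end{proof}

Iterating \eqref{eq:lyap} with $\lambda=1/2$ gives
\begin{equation}\label{eq:lyapn}
\tL^n\nn^p\leq2^{-n}\nn^p+CH^p .
\end{equation}
We introduce the tilted Markov kernel on $X\setminus\{0\}$ and the $N$-compact sets
\[
\cP(f,\mathrm dg):=\frac{H(g)^p}{\rho\,H(f)^p}\,\mu_f(\mathrm dg),\qquad\Sigma_K:=\{f:\ H(f)=1,\ \|f\|\leq K\}.
\]
Then $\cP^n(\Phi/H^p)=(\tL^n\Phi)/H^p$. Suppose that $O\subset X\setminus\{0\}$ is open for $N$ and meets $\cO_f$ for every $f\neq0$. Then $f\mapsto\int_OH^p\dd\mu_f$ is positive, and it is lower semicontinuous for $N$ by \eqref{eq:feller}. Consequently
\begin{equation}\label{eq:minor}
\inf_{f\in\Sigma_K}\cP(f,O)>0\qquad\text{for every }K .
\end{equation}

\begin{prop}\label{prop:PF}
There is a linear functional $\Lambda$ on observables, invariant under $O(2)$ and $f\mapsto-f$, such that
\[
\lim_{n\to\infty}\ \sup_{\Lip(\Phi)\leq1}\big|\tL^n\Phi-\Lambda(\Phi)H^p\big|_\infty=0 .
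\]
\end{prop}

\begin{proof}
By \eqref{eq:lyapn}, the operators $\tL^n$ are uniformly bounded for $|\cdot|_\infty$. If $\Lip(\Phi)\leq1$, then $\tL^n\Phi$ satisfies \eqref{eq:lip} with $\mathfrak n=2^{-n/p}\nn+CH$. By the Arzel\`a--Ascoli argument, every sequence $\tL^{n_j}\Phi_j$ with $n_j\to\infty$ and $\Lip(\Phi_j)\leq1$ has a subsequence converging for $|\cdot|_\infty$. Let $\mathcal K$ be the set of all such limits. Its elements satisfy \eqref{eq:lip} with $\mathfrak n=CH$. Considering $\tL^{n_j-n}\Phi_j$, we also see that $\mathcal K\subset\tL^n\mathcal K$ for every $n$.

Let $d<\infty$ be the supremum over $\Psi\in\mathcal K$ of the oscillation of $\Psi/H^p$ on $X\setminus\{0\}$, and suppose $d>0$. Fix $g_*$ with $H(g_*)=1$. For $\delta$ small, each $\Psi/H^p$ oscillates by at most $d/2$ on the cone
\[
O=\{g\neq0:\ H(g/H(g)-g_*)<\delta\}.
\]
By Lemma~\ref{lem:access}, \eqref{eq:minor} applies to $O$. By \eqref{eq:lyapn} there is $K$ such that, for each $f\neq0$, we have $\cP^n(f,\{\nn\leq KH\})\geq1/2$ for all large $n$. Hence there is $\pi_0>0$, independent of $f$, with $\cP^n(f,O)\geq\pi_0$ for all large $n$. Given $\Psi\in\mathcal K$ and $f,f'\neq0$, take $n$ large and write $\Psi=\tL^n\Psi'$ with $\Psi'\in\mathcal K$. Then
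\[
\frac{\Psi}{H^p}(f)-\frac{\Psi}{H^p}(f')=\cP^n\Big(\frac{\Psi'}{H^p}\Big)(f)-\cP^n\Big(\frac{\Psi'}{H^p}\Big)(f')\leq\pi_0\frac d2+(1-\pi_0)d .
\]
This gives $d\leq(1-\pi_0/2)d$, a contradiction. So $\mathcal K\subset\R H^p$.

It follows that the distance from $\tL^n\Phi$ to $\R H^p$ tends to zero uniformly in $\Phi$. Since $\tL$ is power bounded and fixes $H^p$, the sequences $\tL^n\Phi$ are uniformly Cauchy. The symmetries of the limit follow from those of $\mu$ and $H$.
\end{proof}

\section{Universality for 2D active scalars}\label{s:active}

We now work under Assumption~\ref{ass} and write $\zeta=\zeta_p$. We fix a compact interval $I\subset(0,\infty)$. Constants may depend on $I$, on the datum and on the model.

\subsection{Solutions do not die out}

Every $h\in\R^2$ is a sum of at most $2+|h|/\ell$ vectors of length $\ell$. Hence
\begin{equation}\label{eq:subadd}
\EE\|\delta_h\theta_t\|^p_{L^p_x}\leq(2+|h|/\ell)^p\sup_{|e|=1}\cM_{t,\ell}(\Phi_e),\qquad
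S_p(h)\leq(2+|h|/\ell)^p\sup_{|e|=1}S_p(\ell e).
\end{equation}

\begin{lem}\label{lem:alive}
For $t\in I$, $\ell\leq1$ and $\nu\in(0,1)$ we have $\cM_{t,\ell}(\nn^p)\gtrsim\ell^p$.
\end{lem}

\begin{proof}
The idea is that, with positive probability, the noise carries a piece of the datum far away from the rest. Choose a disc $D$ with $|\int_D\theta_0|=4c_1>0$. Let $\psi$ be a smooth cutoff equal to $1$ on $\DD_1$ and supported in $\DD_2$, and put $\psi_L(x)=\psi(x/L-3e_1)$. Let $T_L$ exchange $D$ and $D+3Le_1$ by translation and fix all other points. Then $\langle\theta_0\circ T_L,\psi_L\rangle\to\int_D\theta_0$ as $L\to\infty$. By \eqref{eq:BG}, for each large $L$ there is a stirring field $v$, with flow $\phi_t$, such that $|\langle\theta_0\circ\phi_1^{-1},\psi_L\rangle|\geq3c_1$.

Under the measure $\PP^\sigma$ associated with $v$, the drift of $\theta$ is $b+\sigma^{-1}v_{t/\sigma}$. The almost sure bounds on $\|\theta\|_{L^1_x}$ and $\|b\theta\|_{L^1_x}$ are unchanged. Testing with $\psi_L\circ\phi_1\circ\phi_{t/\sigma}^{-1}$ on $[0,\sigma]$, and with $\psi_L$ afterwards, we get
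\[
\EE^\sigma\big|\langle\theta_t-\theta_0\circ\phi_1^{-1},\psi_L\rangle\big|\leq C_{L,v}\sqrt\sigma+C/L,\qquad t\in I,\ \sigma<\min I .
\]
Choose $L$, then $v$, then $\sigma$, so that the right-hand side is at most $2c_1$. By \eqref{eq:girs}, $\EE|\langle\theta_t,\psi_L\rangle|^2\gtrsim1$. The variable is bounded, so its $p$-th moment is also bounded below.

Since $\|\chi_R*\theta_t\|_{L^\infty_x}\lesssim R^{-2}$, we deduce that $\EE\|\theta_t-\chi_R*\theta_t\|^p_{L^p_x}\gtrsim1$ for a fixed large $R$. Thus $\sup_{|h|\leq R}\EE\|\delta_h\theta_t\|_{L^p_x}^p\gtrsim1$. We conclude by \eqref{eq:subadd} and $\Phi_e\lesssim\nn^p$.
\end{proof}

\subsection{From one scale to the next}

\begin{prop}\label{prop:renorm}
If $\eps_\ell$ is small enough, then for every $t\in I$ and every observable $\Phi$,
\[
\Big|\int_0^1\cM_{t+s\ell^{2\beta},\ell/2}(\Phi)\dd s-\cM_{t,\ell}(\cL\Phi)\Big|\lesssim\eps_\ell^\vartheta\,\Lip(\Phi)\,\cM_{t,\ell}(\nn^p).
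\]
\end{prop}

\begin{proof}
\emph{Cases a) and c).} The rescaled field $\theta^\ell_s(y)=\theta_{t+s\ell^{2\beta}}(\ell y)$ solves \eqref{eq:lin} with noise $W^\ell$, diffusivity $\kappa=\nu\ell^{-2\alpha}$ and drift $b^\ell_s(y)=\ell^{1-2\alpha}b_{t+s\ell^{2\beta}}(\ell y)$. The $C^\gamma_x$ seminorm of $b^\ell$ is $O(\ell^{1+\gamma-2\alpha})$. Define the moving frame by
\[
\mathrm dZ^x_s=(\chi*b^\ell_s)(Z_s^x)\dd s+(\chi*\mathrm dW_s^\ell)(Z^x_s),\qquad Z_0^x=x .
\]
The coefficients are smooth and divergence-free. The It\^o--Stratonovich correction is half the divergence of the constant matrix $\chi*\chi*C_\ell(0)$, so it vanishes. Hence $x\mapsto Z^x_s$ is almost surely a measure-preserving diffeomorphism \cite[Chapter~4]{Kun90}.

Fix $x$. By L\'evy's characterization, $\int_0^s\mathrm dW^\ell_{s'}(Z^x_{s'}+\cdot)$ is a Wiener process with covariance $C_\ell$. Apply the It\^o--Wentzell formula to $\langle\theta^\ell_s,\psi(\cdot-Z_s^x)\rangle$. The second-order terms due to the noise add up to
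\[
\tfrac12\big(C_\ell(0)-2\chi*C_\ell+\chi*\chi*C_\ell(0)\big):D^2\psi=\tfrac12a_\ell:D^2\psi .
\]
So $\theta^\ell_s(Z^x_s+\cdot)$ solves \eqref{eq:lin} with a noise distributed as $V^\ell$ and with drift $b^\ell_s(Z_s^x+\cdot)-(\chi*b^\ell_s)(Z^x_s)$. This is an $\eps$-system with $\eps\lesssim\eps_\ell^\vartheta$. Call $A^x$ its step and $F^x=\theta_t(\ell x+\ell\,\cdot)$ the datum.

The datum is random, but it is measurable at the initial time. An $\eps$-system conditioned on an event of the initial $\sigma$-algebra is again an $\eps$-system. So \eqref{eq:onestep} extends to simple random data, and then by approximation to $F^x$:
\[
|\EE\,\Phi(A^xF^x)-\EE\,\cL\Phi(F^x)|\lesssim\eps_\ell^\vartheta\Lip(\Phi)\,\EE\|F^x\|^p .
\]
We have $A^xF^x(y)=\theta_{t+\tau\ell^{2\beta}}\big(\ell(Z^x_\tau+\eta)+\ell y/2\big)$, and $x\mapsto Z^x_\tau+\eta$ preserves Lebesgue measure. Integration against $\ell^2\dd x$ gives the claim.

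\emph{Case b).} Here $b$ need not be bounded. Let $\bar\theta$ start from $\theta_t$ at time $t$ and solve the linear equation with drift $\bar b=\chi_\varrho*b$, where $\varrho=\ell^j$. By Lemma~\ref{lem:CZ} and interpolation with $L^1_x$ or $L^\infty_x$, we can fix $j=j(\alpha,p)$ so large that
\begin{equation}\label{eq:replace}
\int_0^1\EE\|(\theta-\bar\theta)_{t+s\ell^{2\beta}}\|_{L^p_x}^p\dd s\lesssim\ell^{2p}.
\end{equation}
For $q$ large, $\|\bar b\|_{L^\infty_x}\lesssim\varrho^{-2/q}\|b\|_{L^q_x}\lesssim\ell^{-(1-2\alpha)/2}$. The rescaled drift is then $O(\ell^{(1-2\alpha)/2})$, and the previous argument, with $\gamma=0$, proves the claim with $\bar\theta$ in place of $\theta$.

Put $M=\cM_{t,\ell}(\nn^p)^{1/p}$, and note that $\int\|g(x+\ell\,\cdot)\|^p\dd x\leq2^p\|g\|^p_{L^p_x}$ for all $g$ and $\ell$. By \eqref{eq:replace} and H\"older's inequality, passing from $\bar\theta$ to $\theta$ costs at most $C\Lip(\Phi)\,\ell^2(M+\ell^2)^{p-1}$. As $M\gtrsim\ell$ by Lemma~\ref{lem:alive}, this is at most $C\Lip(\Phi)\,\ell M^p$.
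\end{proof}

\subsection{Iteration across the inertial range}

Let $\varphi$ be a time weight supported in the interior of $I$. Given a small length $\ell_0$, define
\[
\ell_n=2^{-n}\ell_0,\qquad\varphi_0=\varphi,\qquad\varphi_{n+1}(t)=\int_0^1\varphi_n(t-s\ell_n^{2\beta})\dd s .
\]
All the $\varphi_n$ have the same integral. They are supported within $O(\ell_0^{2\beta})$ of the support of $\varphi$, and $\sup_n\|\varphi_n-\varphi\|_\infty\to0$ as $\ell_0\to0$. Set $\mathfrak m_n(\Phi):=\ell_n^{-\zeta}\cM_{\varphi_n,\ell_n}(\Phi)$. Since $\rho=2^{-\zeta}$, Proposition~\ref{prop:renorm} gives
\begin{equation}\label{eq:rec}
|\mathfrak m_{n+1}(\Phi)-\mathfrak m_n(\tL\Phi)|\leq e_n\Lip(\Phi)\,\mathfrak m_n(\nn^p),\qquad e_n:=C\eps_{\ell_n}^\vartheta .
\end{equation}
The errors decay geometrically away from the two ends of the range, so for every $\bar n$
\begin{equation}\label{eq:sum}
\sum_{n\leq\bar n}e_n\lesssim\ell_0^\vartheta+\eps_{\ell_{\bar n}}^\vartheta .
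\end{equation}

\begin{lem}\label{lem:twosided}
For every time weight there are $c,C,\eps_*>0$ such that
\[
c\,\ell^\zeta\leq\cM_{\varphi,\ell}(H^p)\leq\cM_{\varphi,\ell}(\nn^p)\leq C\ell^\zeta\qquad\text{whenever }\eps_\ell\leq\eps_* .
\]
\end{lem}

\begin{proof}
Put $\lambda=2^{\zeta-p}/8\leq1/8$ and $K=C_\lambda/\lambda$, with $C_\lambda$ from \eqref{eq:lyap}. Let $\ell_*$ be small and $\eps_\ell\leq\ell_*$, and write $\ell=\ell_{\bar n}$ with $\ell_0\in(\ell_*/2,\ell_*]$. Set $x_n=\mathfrak m_n(H^p)$ and $y_n=\mathfrak m_n(\nn^p)$, so that $x_n\leq y_n$. After enlarging the constant in $e_n$, \eqref{eq:rec} gives for $n<\bar n$
\[
|x_{n+1}-x_n|\leq e_ny_n,\qquad y_{n+1}\leq(\lambda+e_n)y_n+\lambda Kx_n .
\]
By \eqref{eq:sum} we can fix $\ell_*$ so that $\sum_{n\leq\bar n}e_n\leq\min\{\lambda,1/(2K)\}$. Constants may now depend on $\ell_*$. We have $y_0\lesssim1$, and Lemma~\ref{lem:alive} gives $y_n\gtrsim2^{-n(p-\zeta)}=(8\lambda)^n$.

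As long as $y_n>Kx_n$, we have $y_{n+1}\leq3\lambda y_n$. In view of the lower bound on $y_n$, this can last for at most $n_*$ steps, with $n_*$ independent of $\nu$ and $\ell$. Choose $\eps_*$ so small that $\bar n>n_*$. There is then a first $n_1\leq n_*$ with $y_{n_1}\leq Kx_{n_1}$, and $1\lesssim x_{n_1}\lesssim1$.

On the other hand, if $y_n\leq Kx_n$, then
\[
|x_{n+1}-x_n|\leq Ke_nx_n\leq x_n/2,\qquad y_{n+1}\leq3\lambda Kx_n\leq Kx_{n+1}.
\]
So the condition propagates up to $\bar n$, and $x_{\bar n}/x_{n_1}$ lies between the products $\prod(1\mp Ke_n)$. Therefore $1\lesssim x_{\bar n}\leq y_{\bar n}\lesssim1$.

This is the claim with $\varphi_{\bar n}$ in place of $\varphi$. To conclude, apply it to a weight $\varphi^+$ which exceeds $\max\varphi$ near the support of $\varphi$, and to a weight $\varphi^-\leq\frac12\max\varphi$ supported in $\{\varphi>\frac12\max\varphi\}$. For $\ell_*$ small, $\varphi^-_n\leq\varphi\leq\varphi^+_n$ for all $n$.
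\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:power} and~\ref{thm:univ}]
Put $\cA(\ell):=\ell^{-\zeta}\cM_{\varphi,\ell}(H^p)$; this also depends on $\nu$. Below, $o(1)$ refers to the inertial limit for all lengths involved, and is uniform over $\Lip(\Phi)\leq1$. We apply Lemma~\ref{lem:twosided} to a weight which is bounded below near the support of $\varphi$. If $\ell_0$ and $\ell_n$ are both inertial, it gives, uniformly in $n$,
\begin{equation}\label{eq:weight}
\mathfrak m_n(\nn^p)\lesssim1,\qquad\mathfrak m_n(\Phi)=\ell_n^{-\zeta}\cM_{\varphi,\ell_n}(\Phi)+o(1).
\end{equation}

\emph{Step 1: dyadic scales.} Sum \eqref{eq:rec} with $\Phi=H^p$, and use \eqref{eq:sum} and \eqref{eq:weight}. Uniformly in $n$,
\begin{equation}\label{eq:dyadic}
\cA(2^{-n}\ell_0)=\cA(\ell_0)+o(1).
\end{equation}
Next fix $k$ and start the iteration at $\ell_0=2^k\ell$. Then $k$ applications of \eqref{eq:rec} give
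\[
\ell^{-\zeta}\cM_{\varphi,\ell}\big(\Phi-\Lambda(\Phi)H^p\big)=\mathfrak m_0\big(\tL^k\Phi-\Lambda(\Phi)H^p\big)+o(1).
\]
The first term on the right is $O(|\tL^k\Phi-\Lambda(\Phi)H^p|_\infty)$, with a constant independent of $k$. Letting $k\to\infty$ and using Proposition~\ref{prop:PF}, we obtain
\begin{equation}\label{eq:ratio}
\ell^{-\zeta}\cM_{\varphi,\ell}(\Phi)=\Lambda(\Phi)\cA(\ell)+o(1).
\end{equation}

\emph{Step 2: all scales.} For $r\in[1/2,1]$, the observables $\Phi^r(f)=H(f(r\,\cdot))^p$ have uniformly bounded Lipschitz constants, and $\cM_{\varphi,\ell}(\Phi^r)=\cM_{\varphi,r\ell}(H^p)$. By \eqref{eq:ratio}, $\cA(r\ell)=c(r)\cA(\ell)+o(1)$ uniformly in $r$, where $c(r)=r^{-\zeta}\Lambda(\Phi^r)$. Hence $\cA(r^k\ell)/\cA(\ell)\to c(r)^k$ for every $k$. By Lemma~\ref{lem:twosided} these ratios stay in a fixed compact subset of $(0,\infty)$, so $c(r)=1$.

Together with \eqref{eq:dyadic}, this shows that $\cA(\ell)=\cA(\ell')+o(1)$ for any two inertial lengths. The length $\ell^\nu=\nu^{1/(1+2\alpha)}$ satisfies $\eps_{\ell^\nu}\leq2\eps_\ell$ for every $\ell$. So \eqref{eq:ratio} holds with $\cA(\ell^\nu)$ in place of $\cA(\ell)$.

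\emph{Step 3: normalization.} By isotropy, $\Lambda(\Phi_e)$ is the same for all unit vectors $e$. By Jensen's inequality and \eqref{eq:subadd},
\[
\cM_{\varphi,\ell}(\nn^p)\leq\iint S_p(\ell(y-y'))\,w(y)w(y')\dd y\dd y'\lesssim\sup_{|e|=1}\cM_{\varphi,\ell}(\Phi_e).
\]
Lemma~\ref{lem:twosided} and \eqref{eq:ratio} now force $\Lambda(\Phi_e)>0$. Both theorems follow with $\Lambda_p=\Lambda/\Lambda(\Phi_e)$ and $A_p^\nu=\Lambda(\Phi_e)\cA(\ell^\nu)$ for small $\nu$. The remaining values of $\nu$ play no role in the limit, and for them we set $A_p^\nu=1$.
\end{proof}

\section{Intermittency and anomalous dissipation}\label{s:interm}

\begin{proof}[Proof of Theorem~\ref{thm:interm}]
\emph{Step 1: the value of $\zeta_2$.} This is in essence known from \cite{DGP25}; we give a short argument. By universality we may take $b=0$. By \eqref{eq:Q} and \eqref{eq:yaglom}, $\cD_{0,T}(r)\lesssim\max\{r^{2\beta},r^2\}$ uniformly in $T$ and $\nu$. Hence $\zeta_2\geq2\beta$.

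Next, $\EE\|\theta_t\|^2_{L^2_x}=G_t(h)+\frac12\EE\|\delta_h\theta_t\|^2_{L^2_x}$ and $\int|G_t|\leq\|\theta_0\|^2_{L^1_x}$. Averaging over $h\in\DD_L$ and $t\leq T$ gives $\EE\|\theta_T\|^2_{L^2_x}\lesssim L^{-2}+L^2/T$ for $L\geq1$. By Lemma~\ref{lem:alive}, $\EE\|\theta_s\|_{L^2_x}^2\geq c>0$ for $s\in[1,2]$. So for a fixed large $T$ and all small $r$ we have $\int_1^2\fint_{\DD_r}(G_s-G_T)\dd s\geq c/2$. By \eqref{eq:yaglom},
\[
\cD_{1,T}(r)\geq\int_1^2\cD_{s,T}(r)\dd s\geq\frac c2\int_0^r\frac{r'\dd r'}{Q_1^\parallel(r')+2\nu}\gtrsim r^{2\beta}\qquad\text{if }\nu\leq r^{2\alpha}.
\]
Hence $\zeta_2\leq2\beta$.

\emph{Step 2: strict concavity.} We now indicate the order by a subscript; in particular $\nn_q$ is the norm of $X_q$. We also allow $q=0$, with $\zeta_0=0$, $\rho_0=1$ and $\nn_0^0=H_0^0=1$. Let $q\in\{0\}\cup(1,\infty)$, $r>q$, $s\in(0,1)$ and $p=(1-s)q+sr>1$. We claim that
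\begin{equation}\label{eq:concave}
\zeta_p>(1-s)\zeta_q+s\zeta_r .
\end{equation}
Suppose not, that is, $\rho_p\geq\rho_q^{1-s}\rho_r^s$. On $X_r$, H\"older's inequality gives
\[
H_p^p\leq\rho_p^{-n}\cL^n\nn_p^p\leq\big(\rho_q^{-n}\cL^n\nn_q^q\big)^{1-s}\big(\rho_r^{-n}\cL^n\nn_r^r\big)^s .
\]
By \eqref{eq:lyapn}, it follows that $H_p^p\lesssim\Gamma^{1-s}H_r^r$, where $\Gamma:=H_q^q/H_r^r$.

Let $(F_n)$ be the Markov chain on $X_r\setminus\{0\}$ with the tilted kernel $\cP$ of order $r$, started at $f$. Then $R_n:=(\rho_r/\rho_q)^n\Gamma(F_n)$ is a positive supermartingale, and
\begin{equation}\label{eq:hell}
0<\frac{H_p^p(f)}{H_r^r(f)}=\Big(\frac{\rho_r}{\rho_p}\Big)^n\EE\,\frac{H_p^p(F_n)}{H_r^r(F_n)}\lesssim\EE R_n^{1-s}.
\end{equation}
We show that $R_n\to0$ almost surely. For $K\geq1$, the set
\[
O=\{g\neq0:\ \Gamma(g)>2K^q\rho_q/\rho_r\}
\]
is open for $N_r$, because $H_r\lesssim N_r$ and, when $q>1$, $H_q\lesssim N_q\leq N_r$. Since $\Gamma(cg)=c^{q-r}\Gamma(g)\to\infty$ as $c\downarrow0$, Lemma~\ref{lem:access} shows that $O$ meets every $\cO_{f'}$ with $f'\neq0$. Also $\Gamma\leq K^q$ on $\Sigma_K$. By \eqref{eq:minor} and homogeneity, whenever $\|F_n\|_r\leq KH_r(F_n)$, the conditional probability that $R_{n+1}>2R_n$ is bounded below.

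By \eqref{eq:lyapn} and Fatou's lemma, $\liminf_n\|F_n\|_r/H_r(F_n)<\infty$ almost surely. The conditional Borel--Cantelli lemma then gives $R_{n+1}>2R_n$ infinitely often. As $R_n$ has a finite limit, this limit is zero. The variables $R_n^{1-s}$ are uniformly integrable, so we contradict \eqref{eq:hell}. This proves \eqref{eq:concave}.

\emph{Step 3: conclusion.} For $q>1$, \eqref{eq:concave} is strict concavity. For $q=0$ it says that $\zeta_p/p$ is strictly decreasing. Finally, $S_r\leq(2\|\theta_0\|_{L^\infty_x})^{r-p}S_p$ for $r>p$. So $\zeta_p$ is nondecreasing, and it is strictly increasing by strict concavity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For i), use $\|\delta_h\theta\|_{L^p_x}\leq|h|\|\nabla\theta\|_{L^p_x}$ and Theorem~\ref{thm:power} with $|h|=L\nu^{1/(2\alpha)}$, where $L$ is a large constant.

For ii), \cite[Theorem~1.11]{GLP26} shows that the viscous solutions converge in probability, in $L^2_TL^2_{\rm loc}$, to the unique inviscid solution. Testing the subsolution $|\theta|$ with a cutoff gives
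\[
\EE\int_{\DD_{2R}^c}|\theta_t|\leq\int_{\DD_R^c}|\theta_0|+Ct/R,\qquad R\geq1 .
\]
Together with the $L^\infty_x$ bound, this gives convergence in $L^p(\Omega\times[0,T]\times\R^2)$. Hence $\cM_{\varphi,\ell}(\Phi)$ converges for each fixed $\ell$. It remains to let $\nu\to0$, and then $\ell\to0$, in Theorems~\ref{thm:power} and~\ref{thm:univ}.
\end{proof}

\appendix
\section{Technical lemmas}\label{s:app}

Both estimates below use the method of negative Sobolev norms of \cite{CM26,GGM26,BG26}.

\begin{lem}\label{lem:H-1}
Let $(V,a)$ be as in Section~\ref{ss:linear}, and let $V'$ be an independent Wiener vector field with bounded variance matrix $a'$. Let $\Xi,J,S,g$ be progressive processes in $L^\infty_{\omega,t}(L^1_x\cap L^2_x)$, with $\Xi_0$ deterministic, such that
\[
\mathrm d\langle\Xi,\psi\rangle=\big(\tfrac12\langle\Xi,a:D^2\psi\rangle+\langle J,\nabla\psi\rangle+\langle S,D^2\psi\rangle\big)\dd t+\langle\Xi\nabla\psi,\mathrm dV\rangle+\langle g\nabla\psi,\mathrm dV'\rangle .
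\]
Then, with an absolute constant,
\[
\sup_{t\leq1}\EE\|\Xi_t\|^2_{\dot H^{-1}_x}\lesssim\|\Xi_0\|^2_{\dot H^{-1}_x}+\EE\int_0^1\Big(\|J\|^2_{L^2_x}+\|\Xi\|_{L^2_x}\|S\|_{L^2_x}+\int g^2\tr a'\Big)\dd t .
\]
\end{lem}

\begin{proof}
All terms are integrable in space, so we may take $\psi=e^{-i\xi\cdot y}$. Let $\sigma_j'$ be the coefficients of $V'$ in an expansion in independent Brownian motions. By It\^o's formula, $\mathcal E(\xi)=\EE|\hat\Xi(\xi)|^2$ satisfies
\begin{equation}\label{eq:spectral}
\begin{split}
\partial_t\mathcal E(\xi)={}&\int|P_k^\perp\xi|^2E_m(k)\big(\mathcal E(\xi+k)-\mathcal E(\xi)\big)\dd k\\
&-2\,\mathrm{Re}\,\EE\big[\overline{\hat\Xi}\,(i\xi\cdot\hat J+\xi\cdot\hat S\xi)\big]+\sum_j\EE\big|\xi\cdot\widehat{\sigma_j'g}\big|^2 .
\end{split}
\end{equation}
We use $2|\xi||\hat\Xi||\hat J|\leq|\hat\Xi|^2+|\xi|^2|\hat J|^2$, multiply by $e^{-t}|\xi|^{-2}$ and integrate. By Plancherel's identity, the second line produces the time integral in the statement.

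Since $|P_k^\perp\xi|=|P^\perp_k(\xi+k)|\leq\min\{|\xi|,|\xi+k|\}$, both parts of the first line are absolutely integrable. Up to the factor $e^{-t}$, they contribute
\[
\int\mathcal E(\xi)\int|P_k^\perp\xi|^2E_m(k)\Big(\frac1{|\xi+k|^2}-\frac1{|\xi|^2}\Big)\dd k\dd\xi .
\]
This is nonpositive. Indeed $E_m$ is radial, and on the circle $|k|=r|\xi|$ the Fourier series of the Poisson kernel gives
\[
\fint_0^{2\pi}\frac{\sin^2u}{1+2r\cos u+r^2}\dd u=\frac12\min\{1,r^{-2}\}\leq\fint_0^{2\pi}\sin^2u\dd u .\qedhere
\]
\end{proof}

The next lemma is a quantitative version of the uniqueness argument of \cite[Section~6.2]{GLP26}.

\begin{lem}\label{lem:CZ}
Assume case b) of Assumption~\ref{ass}. Let $t\geq0$ and $\varrho\in(0,1]$. Let $\bar\theta$ solve \eqref{eq:main} on $[t,t+1]$ with the given drift $\bar b=\chi_\varrho*b$ and with $\bar\theta_t=\theta_t$. Then
\[
\int_t^{t+1}\EE\|\theta_s-\bar\theta_s\|^2_{L^2_x}\dd s\lesssim\varrho^{1-2\alpha}.
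\]
\end{lem}

\begin{proof}
In \eqref{eq:yaglom} for $\theta$ we have $|Y|\lesssim\EE\|b\|_{L^2_x}\|\theta\|_{L^4_x}^2\lesssim1$. Hence $\cD_{t,t+1}(r)\lesssim r^{1-2\alpha}$ for $r\leq1$. Since $\mathscr R_{CZ}$ is bounded on $L^2_x$ and commutes with convolutions,
\begin{equation}\label{eq:bb}
\int_t^{t+1}\EE\|b-\bar b\|^2_{L^2_x}\dd s\lesssim\varrho^{1-2\alpha}.
\end{equation}
The difference $\Xi=\theta-\bar\theta$ satisfies \eqref{eq:spectral} with $m=1$, $J=b\Xi+(b-\bar b)\bar\theta$, $S=\nu\Xi\,\mathrm{Id}$ and $g=0$. We integrate against $\langle\xi\rangle^{-2\beta}$, which is legitimate because $\Xi\in L^2_{\omega,t}H^1_x$. The viscous term has a favourable sign. By \cite[Lemma~A.1]{GLP26} with $s=\beta$, there are $K_1,K_2>0$ such that
\[
\int|P^\perp_k\xi|^2E_1(k)\big(\langle\xi+k\rangle^{-2\beta}-\langle\xi\rangle^{-2\beta}\big)\dd k\leq-K_1+K_2\langle\xi\rangle^{-2\beta}.
\]
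Fix $q<\infty$ with $s_0:=1-2\alpha-2/q>0$. Then $|\xi|\langle\xi\rangle^{-2\beta}\leq\langle\xi\rangle^{-s_0-2/q}$. By Sobolev embedding, $\|b\Xi\|_{H^{-2/q}_x}\lesssim\|b\|_{L^q_x}\|\Xi\|_{L^2_x}$. Therefore
\[
\frac{\mathrm d}{\mathrm ds}\EE\|\Xi\|^2_{H^{-\beta}_x}+K_1\EE\|\Xi\|^2_{L^2_x}\leq K_2\EE\|\Xi\|^2_{H^{-\beta}_x}+C\,\EE\Big[\|\Xi\|_{H^{-s_0}_x}\big(\|\Xi\|_{L^2_x}+\|b-\bar b\|_{L^2_x}\big)\Big].
\]
We have $\|\Xi\|_{H^{-s_0}_x}\leq\delta\|\Xi\|_{L^2_x}+C_\delta\|\Xi\|_{H_x^{-\beta}}$ for every $\delta>0$. Young's inequality, Gr\"onwall's lemma and \eqref{eq:bb} conclude the proof.
\end{proof}

\end{document}
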